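\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exa}[prop]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\numberwithin{equation}{section}

\begin{document}

\title[K\"ahler-Einstein metrics along foliations]{Plurisubharmonic variation of K\"ahler-Einstein metrics along foliations with nef canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Brunella proved that the Poincar\'e metrics on the leaves of a foliation by curves vary plurisubharmonically. We extend this theorem to foliations of any rank, with arbitrary singularities, on compact K\"ahler manifolds, when the canonical bundle of the foliation is nef. For foliations of general type we obtain K\"ahler-Einstein metrics on all the leaves in a Zariski open set. The proof combines a viscosity comparison argument with an adiabatic Monge-Amp\`ere equation that requires no transverse structure.
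\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\F$ be a singular holomorphic foliation of rank $r$ on a compact connected K\"ahler manifold $X$ of dimension $n$. When $r=1$, every hyperbolic leaf carries its Poincar\'e metric. The transverse continuity of this metric was studied by Verjovsky \cite{Ver87}, Candel \cite{Can93} and Lins Neto \cite{LN00}. Brunella \cite{Bru03,Bru10} proved that, unless all the leaves are parabolic, it defines a singular metric with semi-positive curvature on the canonical bundle $K_\F$.

For $r\ge 2$ the natural substitute is a K\"ahler-Einstein metric. Its plurisubharmonic variation is known when the leaves are the fibers of a map: see Schumacher \cite{Sch12}, Berman \cite{Ber13}, P\u{a}un \cite{Pau17} and Cao-Guenancia-P\u{a}un \cite{CGP21} for proper families, and Choi \cite{Choi15} for families of strongly pseudoconvex domains. For general foliations, the pseudo-effectivity of $K_\F$ is understood through the work of Campana-P\u{a}un \cite{CP19} and Ou \cite{Ou25}, but their methods produce no canonical metric. To our knowledge, it has remained open whether Brunella's theorem has a metric analogue in higher rank. The leaves are not closed, they need not be complete near the singular set, and there is no uniformization theorem to start from.

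We answer this question when $K_\F$ is nef. Let $S$ be the singular set of $\F$. Fix a smooth metric $h$ on $K_\F$, with curvature $\theta$. It determines a volume form $\mu$ on each leaf $L\subset X\setminus S$, and the K\"ahler-Einstein equation on $L$ reads
\begin{equation}\label{eq:KE}
(\theta+dd^c u)^r=e^u\mu .
\end{equation}
Let $\f_\F(x)$ be the supremum of $u(x)$ over the viscosity subsolutions $u$ of \eqref{eq:KE} on the leaf through $x$ that are bounded above. We call $e^{\f_\F}\mu$ the \emph{canonical volume form} of $\F$. It is defined leaf by leaf and does not depend on $h$. When $T_\F$ is locally free the upper bound is automatic, so this form depends only on the complex structure of the leaf. For $r=1$ it is the Poincar\'e metric.

\medskip
\noindent{\bf Theorem A.}
{\it Assume that $K_\F$ is nef. Then either $\f_\F\equiv-\infty$, or $\f_\F$ extends to a $\theta$-plurisubharmonic function on $X$.}
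\medskip

Nothing is assumed about the singularities, and no upper semi-continuous regularization is taken. The theorem applies for instance to every foliation on $\mathbb P^n$ with $\deg K_\F\geq0$.

We next ask when the canonical volume form comes from a smooth metric. We say that $\F$ is \emph{of general type off $Z$} if $c_1(K_\F)$ contains a K\"ahler current, with poles along an analytic set $Z\supset S$, whose potential is a smooth subsolution of \eqref{eq:KE} outside $Z$ (Definition \ref{def:barrier}). This is an analytic variant of a notion of Demailly \cite{Dem15}.

\medskip
\noindent{\bf Theorem B.}
{\it Assume that $K_\F$ is nef.
\begin{enumerate}
\item If $\F$ is of general type off $Z$, then on $X\setminus Z$ the function $\f_\F$ is finite and smooth along the leaves, and $\theta+dd^c\f_\F$ restricts to a K\"ahler-Einstein metric on every leaf.
\item If $K_\F$ is big and $\F$ has log nondegenerate singularities, then $\F$ is of general type off some $Z$, and $\f_\F$ is continuous on $X\setminus Z$.
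\end{enumerate}}
\medskip

Log nondegenerate singularities are introduced in Definition \ref{def:lognd}. They include nondegenerate zeros of vector fields, Morse points, and logarithmic singularities with normal crossings.

For foliations without singularities, nefness need not be assumed, because it can be detected along the leaves.

\medskip
\noindent{\bf Theorem C.}
{\it Assume that $S=\emptyset$.
\begin{enumerate}
\item Let $\om$ be a K\"ahler form. The class $\{\theta+\om\}$ is K\"ahler if and only if it contains a smooth form that is positive along the leaves.
\item If $K_\F$ has a smooth metric whose curvature is positive along the leaves, then $K_\F$ is nef, and the leaves carry complete K\"ahler-Einstein metrics that define a continuous metric with semi-positive curvature on $K_\F$.
\end{enumerate}}
\medskip

For $r=1$, part (2) is due to Candel and Brunella. For submersions, Theorem C is contained in \cite{Sch12,Pau17}.

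We do not treat singular foliations whose canonical bundle is not nef. Theorem A is false for them as stated, already for $r=1$ (Example \ref{exa:star}). Brunella's theorem, which has no nefness assumption, uses a finer notion of leaf.

\medskip

Our approach is modelled on the work of Eyssidieux, Guedj and Zeriahi on the collapsing K\"ahler-Ricci flow \cite{EGZ18}. They identify the limit of a collapsing family of Monge-Amp\`ere equations by comparing viscosity sub- and supersolutions away from the singular fibers, and they neutralize the boundary by adding a small multiple of a potential with poles. To use this idea we need a collapsing family attached to $\F$.

If $\F$ is a fibration and $\chi$ is pulled back from a K\"ahler form on the base, the relevant operator is $\gamma\mapsto(\gamma+t\chi)^n$ with $t$ large. A general foliation has no such $\chi$, but the two extreme terms $\gamma^r\wedge\chi^{n-r}$ and $\gamma^n$ still have analogues. Set $D(\gamma)=\gamma^r|_{\F}/\mu$, which extends smoothly by zero across $S$. Fix a K\"ahler form $\om$ and consider
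\begin{equation}\label{eq:main}
D(\gamma)+\e\,\frac{\gamma^n}{\om^n}=e^v,\qquad \gamma=\theta+s\om+dd^cv>0 .
\end{equation}
This equation is elliptic on all of $X$, but it is not concave in general. Our main tool is the following result.

\medskip
\noindent{\bf Theorem D.}
{\it Let $s,\e>0$ and assume that $\{\theta+s\om\}$ is K\"ahler. Then \eqref{eq:main} has a unique smooth solution $v$. Let $\rho\le v$ be smooth outside an analytic set, tend to $-\infty$ along it, and satisfy $\theta+s\om+dd^c\rho\ge c\,\om$ with $c>0$. Then
$$
\gamma\ \ge\ \frac sC\,e^{-A(v-\rho)}\,\om ,
$$
where $A$ and $C$ depend only on $(X,\om,\theta)$ and $c$.}
\medskip

The estimate is of Chern-Lu type \cite{Lu68}, with a barrier in the manner of Tsuji \cite{Ts88}. Its constants involve neither $\e$ nor the derivatives of $\F$, which is why $S$ causes no trouble. The underlying convexity with respect to the inverse of the Hessian is analogous to that used by Alvarez, Lasry and Lions \cite{ALL97} for real equations. The solutions of \eqref{eq:main} are smooth supersolutions of \eqref{eq:KE} on all the leaves at once, and we show that they decrease to $\f_\F$.

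\smallskip

Section \ref{sec:can} introduces the canonical volume form and the general type condition. \emph{Theorem D} is proved in section \ref{sec:adiab}. Section \ref{sec:visc} contains the comparison argument and the proof of \emph{Theorem A}. \emph{Theorems B and C} are proved in section \ref{sec:reg}.

\section{The canonical volume form of a foliation}\label{sec:can}

\subsection{Notation}
We set $dd^c=i\partial\bar\partial$ and identify real $(1,1)$-forms with Hermitian forms. The foliation is a saturated involutive subsheaf $T_\F\subset T_X$ of rank $r$, with $1\le r<n$, and $K_\F=(\det T_\F)^*$. The inclusion gives a section
$$
\sigma\in H^0(X,\Lambda^rT_X\otimes K_\F)
$$
whose zero set is $S$. By a leaf we mean a leaf of the regular foliation on $X\setminus S$.

In a foliated chart $(y,z)\in\C^r\times\C^{n-r}$, the plaques are the sets $\{z=\mathrm{const}\}$. Write $|dy_1\wedge\dots\wedge dy_r|_h^2=e^{-a}$, so that $\theta=dd^ca$. Then
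$$
\mu=r!\,e^a\prod_j i\,dy_j\wedge d\bar y_j,\qquad D(\gamma)=e^{-a}\det(\gamma_{j\bar k})_{1\le j,k\le r}.
$$
For a K\"ahler form $\gamma$ we have $D(\gamma)=|\sigma|^2_{\gamma,h}$, which is smooth on $X$. Equation \eqref{eq:KE} becomes $\det(w_{j\bar k})=e^w$ for $w=a+u$. Hence a smooth solution with $g=(\theta+dd^cu)|_L>0$ satisfies $\Ric g=-g$.

\subsection{Subsolutions}

\begin{defi}
Let $L$ be a leaf and $s\geq0$. An upper semi-continuous function $u:L\to[-\infty,+\infty)$ is an \emph{$s$-subsolution} if the following holds. Whenever $u(x)>-\infty$, $q$ is $C^2$ near $x$ in $L$, and $u-q$ has a local maximum at $x$, we have at $x$
$$
(\theta+s\om+dd^cq)|_L\ge0\quad\text{and}\quad D(\theta+s\om+dd^cq)\ge e^{u(x)} .
$$
A \emph{subsolution} is a $0$-subsolution. For $x\in X\setminus S$, we let $\f_\F(x)$ be the supremum of $u(x)$ over all subsolutions $u$ on the leaf through $x$ that are bounded above.
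\end{defi}

Changing $h$ shifts all subsolutions by a function that is smooth on $X$, so $e^{\f_\F}\mu$ does not depend on $h$. We will use the following form of Ahlfors' lemma.

\begin{lem}\label{lem:ahlfors}
Let $u$ be a subsolution on $L$, and let $f$ be a holomorphic map from the polydisc of radius $R$ in $\C^r$ to $L$. Write $f^*(e^u\mu)=r!\,e^w\prod i\,dt_j\wedge d\bar t_j$. Then $e^{w(0)}\le(2/R^2)^r$.
\end{lem}

\begin{proof}
For $R'<R$, the function $p=\sum_j\log\big(2R'^2/(R'^2-|t_j|^2)^2\big)$ satisfies $\det(p_{j\bar k})=e^p$. Unless $w\equiv-\infty$ on the polydisc of radius $R'$, the difference $w-p$ attains a finite maximum there. At that point $f$ is a local biholomorphism, and the definition gives $e^p\ge e^w$. Thus $w\le p$, and we let $R'\to R$.
\end{proof}

\begin{lem}\label{lem:auto}
If $T_\F$ is locally free, every subsolution is bounded above.
\end{lem}

\begin{proof}
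Near any point of $X$, choose a frame $\xi_1,\dots,\xi_r$ of $T_\F$. The flows of these vector fields preserve $T_\F$, hence $S$. So for $x\notin S$ the map
$$
f_x(t)=\exp(t_1\xi_1)\circ\dots\circ\exp(t_r\xi_r)(x)
$$
sends a polydisc into the leaf of $x$, and the radius can be chosen locally uniformly in $x\in X$. At $t=0$ the density of $f_x^*\mu$ is the value of $\mu$ on the frame, which is a smooth positive function of $x$ across $S$. Apply Lemma \ref{lem:ahlfors} and the compactness of $X$.
\end{proof}

When $r=1$, $T_\F$ is a line bundle. Lemma \ref{lem:ahlfors}, applied to a universal covering map, then shows that $e^{\f_\F}\mu$ is the Poincar\'e metric on hyperbolic leaves and is zero on the others.

\begin{exa}\label{exa:star}
Let $\F$ be an elliptic fibration on a surface, with a fiber of type $I_0^*$. Then $\f_\F=-\infty$ on the smooth fibers. The central component of the singular fiber, with its four singular points removed, is a hyperbolic leaf. So the conclusion of Theorem A fails. Here $K_\F$ has degree $-1$ on the other four components.
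\end{exa}

\subsection{Foliations of general type}

\begin{defi}\label{def:barrier}
Let $Z\subsetneq X$ be an analytic set containing $S$. A \emph{barrier} is a smooth function $\rho\le 0$ on $X\setminus Z$ that tends to $-\infty$ along $Z$ and satisfies, for some $c>0$,
$$
\theta+dd^c\rho\ge c\,\om\quad\text{and}\quad D(\theta+dd^c\rho)\ge e^\rho .
$$
If a barrier exists, we say that $\F$ is \emph{of general type off $Z$}.
\end{defi}

For example, suppose that $\theta+dd^c\rho$ is a K\"ahler current with analytic singularities and that $\rho\le\log|\sigma|^2_{\om,h}+O(1)$. Then $\rho$ minus a large constant is a barrier. For mild singularities much less is required.

Let $\pi:X'\to X$ be a modification, with $X'$ a compact K\"ahler manifold. Let $E=\sum E_i$ be a simple normal crossing divisor, possibly empty, that contains the exceptional locus. Fix a K\"ahler form $\om'\geq\pi^*\om$, and defining sections $s_i$ of the $E_i$ with smooth norms $|s_i|\le1$. On $X'\setminus E\simeq X\setminus\pi(E)$ put
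$$
\om_{\log}=\om'+\sum_i i\,\partial\log|s_i|^2\wedge\bar\partial\log|s_i|^2 .
$$

\begin{defi}\label{def:lognd}
The singularities of $\F$ are \emph{log nondegenerate} if $\pi$ and $E$ can be chosen so that $\inf D(\om_{\log})>0$.
\end{defi}

Blowing up a point $x=0$ gives $\om_{\log}\ge c\,\om/|x|^2$ near it. So the condition holds at any isolated singular point where $|\sigma|\ge c|x|^r$. This covers nondegenerate zeros of vector fields and Morse points. With $\pi=\mathrm{id}$, the condition holds near $E$ whenever $\sigma$ is a nowhere vanishing section of $\Lambda^rT_X(-\log E)\otimes K_\F$ there.

\begin{prop}\label{prop:barrier}
Assume that $K_\F$ is nef and big and that $\F$ has log nondegenerate singularities. Then there are an analytic set $Z$, a function $\rho_*$ on $X\setminus Z$, and barriers $\rho_\delta$ for $0<\delta<1$, such that each $\rho_\delta-\delta\rho_*$ is bounded.
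\end{prop}

\begin{proof}
We work on $X'$ and omit $\pi^*$. By \cite{CT15}, there is a K\"ahler current $\theta+dd^c\rho_0\ge3c_0\om'$ with analytic singularities along the null locus $N$ of $\pi^*K_\F$. Put $Z=\pi(N\cup E)$ and $\ell=\sum\log|s_i|^2$. For $a_0>0$ small, $\rho_*=\rho_0+a_0\ell$ satisfies $\theta+dd^c\rho_*\ge2c_0\om'$ outside $N\cup E$.

Since $K_\F$ is nef, there are smooth functions $w_\delta$ on $X$ with $\theta+dd^cw_\delta\ge-\delta c_0\om/2$. Set $b=\delta a_0/r$ and
$$
\rho_\delta=(1-\delta)w_\delta+\delta\rho_*+\eta\sum_i|s_i|^{2b}-C .
$$
Outside $E$ we have
$$
dd^c|s_i|^{2b}\ge b^2|s_i|^{2b}\,i\,\partial\log|s_i|^2\wedge\bar\partial\log|s_i|^2-C'\om' .
$$
So for $\eta>0$ small, $\theta+dd^c\rho_\delta$ dominates both $\delta c_0\om'$ and $c_\delta e^{b\ell}\om_{\log}$, for some $c_\delta>0$. Therefore $D(\theta+dd^c\rho_\delta)\ge c'_\delta e^{\delta a_0\ell}$, which is at least $e^{\rho_\delta}$ when $C$ is large.
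\end{proof}

The set $Z$ constructed here lies in the union of $\pi(E)$ and the null locus of $K_\F$. In particular $Z\subset\pi(E)$ when $K_\F$ is ample.

\section{The adiabatic equation}\label{sec:adiab}

To treat Theorems C and D together, we study the slightly more general equation
\begin{equation}\label{eq:gen}
\Big(t\,D(\gamma)+\e\,\frac{\gamma^n}{\om^n}\Big)\Big(\frac{\gamma^n}{\om^n}\Big)^{\kappa}=e^v,\qquad\gamma=\theta+s\om+dd^cv>0 .
\end{equation}
Here $t,\kappa\in[0,1]$ and $s>0$. We assume that either $\e>0$, or else $\e=0$, $t,\kappa>0$ and $S=\emptyset$.

Fix $B>0$ such that $\Ric\om\ge-B\om$, $\theta+\Ric\om\ge-B\om$, and the bisectional curvature of $\om$ is at most $B$.

\subsection{A curvature inequality}
Let $v$ be a smooth solution of \eqref{eq:gen}. Put
$$
Q_1=tD(\gamma),\qquad Q_2=\e\,\frac{\gamma^n}{\om^n},\qquad\lambda=\frac{Q_2}{Q_1+Q_2},\qquad m=\lambda+\kappa>0 .
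$$
The derivative of the logarithm of the left-hand side of \eqref{eq:gen} with respect to $\gamma$, in the direction of a $(1,1)$-form $\beta$, is
$$
P(\beta)=(1-\lambda)\tr_\F\beta+m\tr_\gamma\beta .
$$
Here $\tr_\F\beta$ is the trace of $\beta|_{T_\F}$ with respect to $\gamma|_{T_\F}$, and the first term is zero where $Q_1=0$. Being the derivative of a smooth function, $P$ has smooth coefficients on $X$. The operator $\mathcal Lu=P(dd^cu)$ is elliptic, and
\begin{equation}\label{eq:P}
P(\gamma)\le2n,\qquad P(\om)\ge m\tau,\qquad\text{where }\tau:=\tr_\gamma\om .
\end{equation}

Let $R$ be the curvature tensor of $\gamma$. Define a Hermitian form $R_P$ by
$$
R_P(\xi,\bar\xi)=P\big(R(\cdot,\cdot,\xi,\bar\xi)\big)=P\big(R(\xi,\bar\xi,\cdot,\cdot)\big).
$$
The two expressions agree because $\gamma$ is K\"ahler.

\begin{lem}\label{lem:RP}
We have $R_P\ge s\om-\gamma-Bm\,\om$.
\end{lem}

\begin{proof}
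By continuity we may work outside $S$. Recall that a holomorphic section $f$ of a Hermitian bundle with curvature $\Theta$ satisfies
\begin{equation}\label{eq:section}
dd^c\log|f|^2\ge-\langle i\Theta f,f\rangle/|f|^2
\end{equation}
where it does not vanish. Apply this to $\sigma$. If $e_1,\dots,e_r$ is a $\gamma$-orthonormal basis of $T_\F$, we obtain
$$
dd^c\log D(\gamma)(\xi,\bar\xi)\ge-\sum_{j=1}^rR(\xi,\bar\xi,e_j,\bar e_j)-\theta(\xi,\bar\xi).
$$
We also have $dd^c\log(\gamma^n/\om^n)=\Ric\om-\Ric\gamma$. By convexity of $(x_1,x_2)\mapsto\log(e^{x_1}+e^{x_2})$,
$$
dd^c\log(Q_1+Q_2)\ge(1-\lambda)\,dd^c\log Q_1+\lambda\,dd^c\log Q_2 ,
$$
where a term with coefficient zero is omitted. Taking $dd^c\log$ of \eqref{eq:gen} therefore gives
$$
\gamma-\theta-s\om=dd^cv\ge-R_P-(1-\lambda)\theta+m\Ric\om .
$$
Hence $R_P\ge s\om-\gamma+\lambda(\theta+\Ric\om)+\kappa\Ric\om$.
\end{proof}

\subsection{The lower bound}

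\begin{lem}\label{lem:CL}
We have $\mathcal L\log\tau\ge\dfrac sn\,\tau-1-2B\,P(\om)$.
\end{lem}

\begin{proof}
At a given point, choose a $\gamma$-orthonormal basis $(e_a)$ of $T_X$ that diagonalizes $\om$, with eigenvalues $\om_a$. Apply \eqref{eq:section} to the identity of $T_X$, viewed as a section of $(T_X^*,\gamma)\otimes(T_X,\om)$. Its squared norm is $\tau$, so
$$
dd^c\log\tau(\eta,\bar\eta)\ge\frac1\tau\sum_a\om_aR(\eta,\bar\eta,e_a,\bar e_a)-B\,|\eta|^2_\om .
$$
Applying $P$ and Lemma \ref{lem:RP}, we get
$$
\mathcal L\log\tau\ge\frac1\tau\sum_a\om_aR_P(e_a,\bar e_a)-BP(\om)
\ge(s-Bm)\frac{\sum\om_a^2}{\tau}-1-BP(\om).
$$
Now use $\tau/n\le\sum\om_a^2/\tau\le\tau$ and \eqref{eq:P}.
\end{proof}

\begin{prop}\label{prop:lower}
Let $\rho\le v$ be smooth outside a possibly empty analytic set and tend to $-\infty$ along it. Assume that $\theta+s\om+dd^c\rho\ge c\,\om$, and put $A=2B/c$. Then
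$$
\tr_\gamma\om\le\frac{n(1+2nA)}{s}\,e^{A(v-\rho)} .
$$
\end{prop}

\begin{proof}
We have $\mathcal L(\rho-v)\ge cP(\om)-2n$. So $H=\log\tau+A(\rho-v)$ satisfies $\mathcal LH\ge s\tau/n-1-2nA$. The function $H$ attains its maximum outside the analytic set, and at that point $H\le\log\tau\le\log\big(n(1+2nA)/s\big)$.
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:exist}
Assume that $\{\theta+s\om\}$ is K\"ahler. Then \eqref{eq:gen} with $t=1$ has a unique smooth solution.
\end{prop}

\begin{proof}
The left-hand side is increasing in $\gamma$, so uniqueness follows from the maximum principle.

For existence, consider \eqref{eq:gen} with parameters $(t,\e_t)$, where $\e_t=1-t+t\e$ and $0\le t\le1$. At $t=0$ this is a Monge-Amp\`ere equation, solved by the Aubin-Yau theorem \cite{Au78,Yau78}. The linearization $\mathcal L-1$ is invertible, so the set of $t$ for which a solution exists is open. It remains to prove estimates that are uniform in $t$. In this proof, constants may depend on $s$, $\e$ and $\kappa$.

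\smallskip
\noindent{\it Step 1. Second order bounds.}
Choose $v_0$ with $\gamma_0=\theta+s\om+dd^cv_0>0$. At a maximum of $v$ we have $\gamma\le\theta+s\om$, and at a minimum of $v-v_0$ we have $\gamma\ge\gamma_0$. Moreover $tD(\om)+\e_t$ is bounded below by a positive constant, since $\e>0$ or $S=\emptyset$. It follows that $|v|\le C$.

Proposition \ref{prop:lower}, with $\rho=v_0-C$, gives $\gamma\ge\om/C$. The equation then bounds $\gamma^n/\om^n$ from above. Indeed, this is immediate if $\e>0$. If $\e=0$, the first factor in \eqref{eq:gen} is bounded below and $\kappa>0$. Hence
$$
C^{-1}\om\le\gamma\le C\om .
$$
In particular $v$ is bounded in $C^1$, and $\mathcal L$ is uniformly elliptic.

\smallskip
\noindent{\it Step 2. A H\"older bound for $\gamma$.}
We run the Evans-Krylov argument \cite[\S17.4]{GT} on the inverse matrix $N=(\gamma^{j\bar k})$, in a coordinate ball. For a constant $(1,0)$-form $\xi$, put $w_\xi=|\xi|^2_\gamma$, which is a linear function of $N$. The Bochner formula for the holomorphic form $\xi$ and Lemma \ref{lem:RP} give
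\begin{equation}\label{eq:w}
\mathcal Lw_\xi\ge R_P(\xi^\sharp,\bar\xi^\sharp)\ge-C|\xi|^2 ,
\end{equation}
where $\xi^\sharp$ is the $\gamma$-dual vector.

Write the logarithm of \eqref{eq:gen} as $G(x,N(x))=v(x)$. On the convex set $\{C^{-1}I\le N\le CI\}$, the function $G$ is smooth and $-\partial G/\partial N$ is uniformly positive definite. Since $v$ is Lipschitz,
$$
|G(x,N(y))-G(x,N(x))|\le C|x-y| .
$$
We use the mean value formula and the Motzkin-Wasow lemma (\cite[Lemma 17.13]{GT}; see \cite{Bl12} for Hermitian matrices). They provide fixed forms $\xi_1,\dots,\xi_p$, such that the functions $w_k=w_{\xi_k}$ determine $N$, and numbers $\beta_k(x,y)\in[C^{-1},C]$ with
\begin{equation}\label{eq:MW}
\sum_k\beta_k(x,y)\big(w_k(y)-w_k(x)\big)\le C|x-y| .
\end{equation}

Consider concentric balls $B_\varrho\subset B_{2\varrho}$. Put $M_k=\sup_{B_{2\varrho}}w_k$ and $O(\varrho)=\sum_k\operatorname{osc}_{B_\varrho}w_k$. Fix $l$, and apply \eqref{eq:MW} with $x$ a minimum point of $w_l$ on $\overline B_{2\varrho}$. Adding $M_l-w_l(y)$ to the resulting bound for $w_l(y)-w_l(x)$, and summing over $l$, we find
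$$
O(2\varrho)\le C\varrho+C\sum_k\big(M_k-w_k(y)\big)\qquad\text{for all }y\in B_\varrho .
$$
By \eqref{eq:w} and the weak Harnack inequality \cite[Theorem 9.22]{GT}, for some $q>0$ the $L^q$-mean of $M_k-w_k$ over $B_\varrho$ is at most $C\big(O(2\varrho)-O(\varrho)+\varrho^2\big)$. Therefore
$$
O(\varrho)\le(1-C^{-1})\,O(2\varrho)+C\varrho .
$$
So $N$, and hence $\gamma$, is bounded in $C^\alpha$ for some $\alpha>0$. Schauder theory gives the estimates of higher order.
\end{proof}

Theorem D follows from Propositions \ref{prop:lower} and \ref{prop:exist} with $t=1$ and $\kappa=0$.

\section{The viscosity approach}\label{sec:visc}

In this section $K_\F$ is nef, so \eqref{eq:main} has a solution $v_{s,\e}$ for all $s,\e\in(0,1]$. We write $\gamma_{s,\e}$ for the corresponding K\"ahler form.

Suppose that $s\le s'$ and $\e\le\e'$. At a maximum of $v_{s,\e}-v_{s',\e'}$ we have $\gamma_{s,\e}\le\gamma_{s',\e'}$, and the equation gives $v_{s,\e}\le v_{s',\e'}$. We can thus define the decreasing limits
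$$
\f_s=\lim_{\e\to0}v_{s,\e},\qquad\f_0=\lim_{s\to0}\f_s=\lim_{s\to0}v_{s,s}.
$$
For $0\le s\le1$, the function $\f_s$ is bounded above by $\max v_{1,1}$. It is either $(\theta+s\om)$-plurisubharmonic on $X$ or identically $-\infty$.

\subsection{A maximum principle along the leaves}

\begin{lem}\label{lem:max}
Let $\Omega\subset X\setminus S$ be open, and let $Y$ be a union of leaves of $\F|_\Omega$. Let $H:Y\to[-\infty,+\infty)$ be upper semi-continuous on each leaf, with finite supremum $M$. Assume that $\{H\ge M-1\}$ is relatively compact in $\Omega$. Then for every $\eta>0$ there are $x\in Y$ and a smooth function $q$ near $x$ in its leaf such that
$$
H(x)>M-\eta,\qquad dd^cq\le\eta\,\om,
$$
and $H-q$ has a local maximum at $x$ along the leaf.
\end{lem}

\begin{proof}
Take a maximizing sequence that converges in $\Omega$, and a foliated chart $\{|y|<2,\ |z|<1\}\Subset\Omega$ centered at its limit. Choose $b\in(0,\eta)$ with $b\,dd^c|y|^2\le\eta\,\om$. Pick a term $(y_j,z_j)$ of the sequence with $|y_j|<1/2$ and $H(y_j,z_j)>M-b$, and set $q=b|y-y_j|^2$. On the ball $\{|y-y_j|\le1,\ z=z_j\}$, the function $H-q$ is at most $M-b$ on the boundary. So its maximum is attained at an interior point $x$, and $H(x)\ge H(y_j,z_j)$.
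\end{proof}

\subsection{Comparison}

\begin{prop}\label{prop:comp}
If $u$ is a subsolution on a leaf $L$ and is bounded above, then $u\le v_{s,\e}$ on $L$ for all $s,\e$.
\end{prop}

\begin{proof}
We may assume $u\not\equiv-\infty$. Write $v=v_{s,\e}$ and $\gamma=\gamma_{s,\e}$. The function $\psi=\log|\sigma|^2_{\om,h}$, shifted by a constant so that $\psi\le0$, tends to $-\infty$ along $S$. By \eqref{eq:section}, it satisfies $dd^c\psi\ge-B_1\om$ for some $B_1>0$.

Let $0<\delta<s/(2B_1)$ and $0<\eta<s/2$. Lemma \ref{lem:max} applies to $H=u+\delta\psi-v$, with $Y=L$ and $\Omega=X\setminus S$. At the resulting point $x$, the function $v-\delta\psi+q$ is a test function for $u$. Along $L$ we thus have
$$
0\le\theta+dd^c(v-\delta\psi+q)\le\gamma-s\om+\delta B_1\om+\eta\,\om\le\gamma .
$$
Hence $e^{u(x)}\le D(\gamma)<e^{v(x)}$, so that $H(x)<0$ and $\sup H\le\eta$. Let $\eta\to0$, and then $\delta\to0$.
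\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{prop:limit}
For $0\le s\le 1$, the restriction of $\f_s$ to every leaf is an $s$-subsolution.
\end{prop}

\begin{proof}
Write $\f_s$ as the decreasing limit of $v_j=v_{s_j,\e_j}$, with $s_j\to s$ and $\e_j\to0$. Work in a foliated chart centered at a point where $\f_s$ is finite. Let $q(y)$ be a $C^2$ function with $\f_s(\cdot,0)\le q$ and equality at $y=0$. Adding $|y|^4$ to $q$, we may assume that equality holds only there.

For $k\ge1$, let $x_{j,k}$ be a maximum point of $v_j-q(y)-k|z|^2$ on a fixed small closed polydisc. This maximum is nonnegative, because $v_j\ge\f_s$. After extraction, $x_{j,k}$ converges to some $x_k=(y_k,z_k)$ as $j\to\infty$. Since the $v_j$ are continuous and decrease to $\f_s$,
$$
\f_s(x_k)\ge\limsup_jv_j(x_{j,k})\ge q(y_k)+k|z_k|^2 .
$$
As $\f_s$ is bounded above, $z_k\to0$. As $\f_s$ is upper semi-continuous and the contact is strict, $y_k\to0$.

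So for $k$ large, and then $j$ large, $x_{j,k}$ is an interior point. There
$$
0<\gamma_{s_j,\e_j}\le\theta+s_j\om+dd^cq+k\,dd^c|z|^2 .
$$
The last term vanishes along the leaves. Thus at $x_{j,k}$ the form $\theta+s_j\om+dd^cq$ is positive along the leaves, and \eqref{eq:main} gives
$$
e^q\le e^{v_j}\le D(\theta+s_j\om+dd^cq)+\e_jC_k ,
$$
with $C_k$ independent of $j$. Let $j\to\infty$, and then $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem A}
Proposition \ref{prop:comp} gives $\f_\F\le\f_0$ on $X\setminus S$. By Proposition \ref{prop:limit}, the restriction of $\f_0$ to each leaf is a subsolution, and it is bounded above. So $\f_0\le\f_\F$. Hence $\f_\F=\f_0$ on $X\setminus S$, and $\f_0$ is $\theta$-plurisubharmonic or identically $-\infty$. \qed

\medskip
In particular, negative curvature on a single leaf constrains almost all the others.

\begin{coro}
Assume that $K_\F$ is nef, that $T_\F$ is locally free, and that one leaf carries a K\"ahler metric $g$ with $\Ric g\le-g$. Then the union of the leaves that receive a holomorphic map from $\C^r$ of generic rank $r$ is pluripolar.
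\end{coro}

\begin{proof}
The function $\log(g^r/\mu)$ is a subsolution, and it is bounded above by Lemma \ref{lem:auto}. So $\f_0\not\equiv-\infty$. If a leaf $L$ receives such a map, Lemma \ref{lem:ahlfors} shows that $\f_0=-\infty$ on an open subset of $L$. As $\f_0$ is quasi-plurisubharmonic, it equals $-\infty$ on all of $L$.
\end{proof}

\section{Regularity of the canonical volume form}\label{sec:reg}

\subsection{Smoothness along the leaves}
Assume that $K_\F$ is nef and that we are in one of the following situations.
\begin{enumerate}
\item[(a)] $\rho$ is a barrier on $X\setminus Z$.
\item[(b)] $S=Z=\emptyset$, and $\rho\le0$ is a smooth function on $X$ such that $\theta+dd^c\rho\ge c\,\om$ along the leaves and $D(\theta+dd^c\rho)\ge e^\rho$.
\end{enumerate}
In this subsection and the next, leaves are those of $\F|_{X\setminus Z}$. We put $A=2B/c$.

\begin{prop}\label{prop:smooth}
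On $X\setminus Z$ we have $\f_0\ge\rho$, and $\f_0$ is a smooth solution of \eqref{eq:KE} on each leaf. Along the leaves,
$$
\theta+dd^c\f_0\ge C^{-1}e^{-A'(\f_0-\rho)}\om
$$
for some constants $A',C$. The derivatives of $\f_0$ along the leaves are bounded on compact subsets of $X\setminus Z$.
\end{prop}

\begin{proof}
At a maximum of $\rho-v_{s,\e}$ we have $\gamma_{s,\e}\ge\theta+dd^c\rho$, hence $e^{v_{s,\e}}\ge e^\rho$. So $\rho\le\f_0\le\f_s\le v_{s,\e}$.

\smallskip
\noindent{\it Step 1. The limit $\e\to0$.}
Fix $s>0$. We claim that
\begin{equation}\label{eq:Cs}
\gamma_{s,\e}\ge C_s^{-1}e^{-A(v_{s,\e}-\rho)}\om ,
\end{equation}
with $C_s$ independent of $\e$. In case (a) this is Theorem D. In case (b) the functions $v_{s,\e}$ are uniformly bounded, and we apply Theorem D to a smooth K\"ahler potential of the class $\{\theta+s\om\}$.

Since $D(\gamma_{s,\e})\le e^{v_{s,\e}}\le C$, it follows that along the leaves $\gamma_{s,\e}$ is comparable to $\om$. This holds uniformly in $\e$ and locally uniformly on $X\setminus Z$. So on each plaque, $v_{s,\e}$ converges to $\f_s$ locally in $C^1$, and $\f_s$ has bounded Laplacian.

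Put $g=(\theta+s\om+dd^c\f_s)|_L$. By the continuity of the Monge-Amp\`ere operator \cite{BT82}, $g^r\le e^{\f_s}\mu$. The reverse inequality holds in the viscosity sense by Proposition \ref{prop:limit}, hence in the pluripotential sense by \cite[Theorem 1.9]{EGZ11}. Therefore
\begin{equation}\label{eq:twisted}
g^r=e^{\f_s}\mu .
\end{equation}
We now use Wang's theorem \cite{Wa12}. It states that a continuous plurisubharmonic solution of $\det(w_{j\bar k})=f$ with bounded Laplacian satisfies interior $C^{2,\alpha}$ estimates, provided $f$ is H\"older continuous and bounded below by a positive constant. With Schauder theory, this shows that $\f_s$ is smooth on each leaf. By \eqref{eq:twisted}, $\Ric g=-g+s\om\ge-g$.

\smallskip
\noindent{\it Step 2. An estimate independent of $s$.}
Put $\tau=\tr_g(\om|_L)$. This is a function on $X\setminus Z$ that is smooth along the leaves. By \eqref{eq:Cs}, $\tau\le rC_se^{A(\f_s-\rho)}$. The Chern-Lu inequality for the holomorphic immersion $(L,g)\to(X,\om)$ gives
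$$
\Delta_g\log\tau\ge-1-B\tau,\qquad\text{where }\Delta_g=\tr_gdd^c .
$$
We also have $\Delta_g(\rho-\f_s)\ge c\tau-r$ and $\Delta_g\rho\ge-C_1\tau$, for some $C_1>0$. Set $A'=A+3/c$, so that $A'c-B\ge3$. For $0<\delta<1/C_1$, the function
$$
H=\log\tau+A'(\rho-\f_s)+\delta\rho
$$
then satisfies $\Delta_gH\ge2\tau-1-A'r$.

Moreover $H\le\log(rC_s)+\delta\rho$. So Lemma \ref{lem:max} applies with $Y=\Omega=X\setminus Z$ and any $\eta\le1$. At the resulting point, $\Delta_gH\le\eta\tau\le\tau$. Hence $\tau\le1+A'r$ there, and so $H\le\log(1+A'r)$ there. Letting $\eta\to0$ and then $\delta\to0$, we obtain on $X\setminus Z$
$$
\tau\le(1+A'r)\,e^{A'(\f_s-\rho)} .
$$

\smallskip
\noindent{\it Step 3. The limit $s\to0$.}
By Step 2 and \eqref{eq:twisted}, $g$ is comparable to $\om|_L$, uniformly in $s$ and locally uniformly on $X\setminus Z$. As in Step 1, all the derivatives of $\f_s$ along the leaves are then locally uniformly bounded. We can let $s\to0$ in \eqref{eq:twisted} and in the bound of Step 2.
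\end{proof}

\subsection{Transverse continuity}
The next argument uses the same perturbation of a subsolution as the proof of \cite[Theorem E]{EGZ18}.

\begin{prop}\label{prop:cont}
Assume moreover that for every $\delta>0$ there is a constant $C_\delta$ with $\f_0\ge\delta\rho-C_\delta$. Then $\f_0$ is continuous on $X\setminus Z$.
\end{prop}

\begin{proof}
Let $\f_*$ be the lower semi-continuous regularization of $\f_0$ on $X\setminus Z$. It satisfies the same lower bounds as $\f_0$. Fix $\delta\in(0,1)$. The function
$$
W=(1-\delta)\f_0+\delta\rho-\f_*
$$
is upper semi-continuous and at most $C+\delta\rho/2$. So it attains its maximum at some $x\in X\setminus Z$.

Choose $x_j\to x$ with $\f_0(x_j)\to\f_*(x)$. By Proposition \ref{prop:smooth}, after extraction, the restrictions of $\f_0$ to the plaques through the $x_j$ converge smoothly. Their limit $w$ solves \eqref{eq:KE} on the plaque through $x$, and satisfies $w\ge\f_*$ and $w(x)=\f_*(x)$. On this plaque, $(1-\delta)\f_0+\delta\rho-w$ therefore has a maximum at $x$. Hence at $x$, along the leaf,
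$$
\theta+dd^cw\ge(1-\delta)(\theta+dd^c\f_0)+\delta(\theta+dd^c\rho).
$$
The concavity of $\log\det$ gives $w(x)\ge(1-\delta)\f_0(x)+\delta\rho(x)$. Thus $W\le0$. Letting $\delta\to0$ yields $\f_0\le\f_*$.
\end{proof}

\subsection{Proof of Theorem B}
Since $\f_\F=\f_0$ on $X\setminus S$, part (1) is Proposition \ref{prop:smooth} in case (a).

For part (2), take the barriers $\rho_\delta$ of Proposition \ref{prop:barrier}, and set $\rho=\rho_{1/2}$. Proposition \ref{prop:smooth}, applied to each $\rho_\delta$, gives $\f_0\ge\rho_\delta\ge2\delta\rho-C_\delta$. So Proposition \ref{prop:cont} applies. \qed

\subsection{Proof of Theorem C}
(1) Only one implication needs proof. Let $u$ be a smooth function such that $\theta+\om+dd^cu$ is at least $c\,\om$ along the leaves. Choose $B_2>0$ so that this form is at least $-B_2\om$ on $X$.

Suppose that $\{\theta+\om\}$ is not K\"ahler. Then the set of $s$ for which $\{\theta+s\om\}$ is K\"ahler is an interval $(s_0,+\infty)$ with $s_0\ge1$. Put $A=2B/c$, and fix $\kappa\in(0,1]$ with $\kappa(2B+AB_2)\le1/(2n)$. For $s\in(s_0,s_0+1]$, Proposition \ref{prop:exist} provides a solution $v$ of \eqref{eq:gen} with $t=1$ and $\e=0$. The constants below do not depend on $s$.

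Here $P=\tr_\F+\kappa\tr_\gamma$, so
$$
P(\om)=\tr_\F\om+\kappa\tau,\qquad\mathcal L(u-v)\ge c\tr_\F\om-\kappa B_2\tau-2n .
$$
With Lemma \ref{lem:CL}, this gives
$$
\mathcal L\big(\log\tau+A(u-v)\big)\ge\frac{\tau}{2n}-1-2nA .
$$
By the maximum principle,
\begin{equation}\label{eq:last}
\tau\le C\exp\Big(A\big(v-u-\min_X(v-u)\big)\Big).
\end{equation}

At a minimum point of $v-u$, \eqref{eq:last} bounds $\gamma^n/\om^n$ from below. At the same point $\gamma\ge\theta+\om+dd^cu$, so $D(\gamma)$ is also bounded below. The equation then gives $\min_X(v-u)\ge-C$. At a maximum point of $v$ we have $\gamma\le\theta+s\om$, so $v\le C$.

Hence \eqref{eq:last} yields $\gamma\ge2c'\om$, with $c'>0$ independent of $s$. The class $\{\theta+(s-c')\om\}$ is therefore K\"ahler. For $s$ close to $s_0$, this contradicts the definition of $s_0$.

\smallskip
(2) Applying (1) to $s\om$ for every $s>0$ shows that $K_\F$ is nef. After subtracting a constant from the weight of the given metric, we are in situation (b). So $\f_0$ is bounded, and it is $\theta$-plurisubharmonic by Theorem A. By Proposition \ref{prop:smooth}, it defines on each leaf a K\"ahler-Einstein metric that dominates $C^{-1}\om$. This metric is complete because $X$ is compact and $\F$ is regular. Finally, $\f_0$ is continuous by Proposition \ref{prop:cont}. \qed

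\begin{thebibliography}{CGP21}

\bibitem[ALL97]{ALL97} O.~Alvarez, J.-M.~Lasry, P.-L.~Lions: {\it Convex viscosity solutions and state constraints.} J. Math. Pures Appl. {\bf 76} (1997), 265--288.

\bibitem[Au78]{Au78} T.~Aubin: {\it \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes.} Bull. Sci. Math. {\bf 102} (1978), 63--95.

\bibitem[BT82]{BT82} E.~Bedford, B.~A.~Taylor: {\it A new capacity for plurisubharmonic functions.} Acta Math. {\bf 149} (1982), 1--40.

\bibitem[Ber13]{Ber13} R.~Berman: {\it Relative K\"ahler-Ricci flows and their quantization.} Anal. PDE {\bf 6} (2013), 131--180.

\bibitem[B\l 12]{Bl12} Z.~B\l ocki: {\it The Calabi-Yau theorem.} In Complex Monge-Amp\`ere equations and geodesics in the space of K\"ahler metrics, Lecture Notes in Math. {\bf 2038}, Springer (2012).

\bibitem[Bru03]{Bru03} M.~Brunella: {\it Subharmonic variation of the leafwise Poincar\'e metric.} Invent. Math. {\bf 152} (2003), 119--148.

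\bibitem[Bru10]{Bru10} M.~Brunella: {\it Uniformisation of foliations by curves.} In Holomorphic dynamical systems, Lecture Notes in Math. {\bf 1998}, Springer (2010).

\bibitem[CP19]{CP19} F.~Campana, M.~P\u{a}un: {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles.} Publ. Math. IH\'ES {\bf 129} (2019), 1--49.

\bibitem[Can93]{Can93} A.~Candel: {\it Uniformization of surface laminations.} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 26} (1993), 489--516.

\bibitem[CGP21]{CGP21} J.~Cao, H.~Guenancia, M.~P\u{a}un: {\it Variation of singular K\"ahler-Einstein metrics: positive Kodaira dimension.} J. Reine Angew. Math. {\bf 779} (2021), 1--36.

\bibitem[Choi15]{Choi15} Y.-J.~Choi: {\it Variations of K\"ahler-Einstein metrics on strongly pseudoconvex domains.} Math. Ann. {\bf 362} (2015), 121--146.

\bibitem[CT15]{CT15} T.~Collins, V.~Tosatti: {\it K\"ahler currents and null loci.} Invent. Math. {\bf 202} (2015), 1167--1198.

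\bibitem[Dem15]{Dem15} J.-P.~Demailly: {\it Towards the Green-Griffiths-Lang conjecture.} In Analysis and geometry, Springer Proc. Math. Stat. {\bf 127} (2015).

\bibitem[EGZ11]{EGZ11} P.~Eyssidieux, V.~Guedj, A.~Zeriahi: {\it Viscosity solutions to degenerate complex Monge-Amp\`ere equations.} Comm. Pure Appl. Math. {\bf 64} (2011), 1059--1094.

\bibitem[EGZ18]{EGZ18} P.~Eyssidieux, V.~Guedj, A.~Zeriahi: {\it Convergence of weak K\"ahler-Ricci flows on minimal models of positive Kodaira dimension.} Comm. Math. Phys. {\bf 357} (2018), 1179--1214.

\bibitem[GT]{GT} D.~Gilbarg, N.~Trudinger: {\it Elliptic partial differential equations of second order.} Second edition, Springer (1983).

\bibitem[LN00]{LN00} A.~Lins Neto: {\it Uniformization and the Poincar\'e metric on the leaves of a foliation by curves.} Bol. Soc. Brasil. Mat. {\bf 31} (2000), 351--366.

\bibitem[Lu68]{Lu68} Y.-C.~Lu: {\it Holomorphic mappings of complex manifolds.} J. Differential Geom. {\bf 2} (1968), 299--312.

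\bibitem[Ou25]{Ou25} W.~Ou: {\it A characterization of uniruled compact K\"ahler manifolds.} Preprint, arXiv:2501.18088.

\bibitem[Pau17]{Pau17} M.~P\u{a}un: {\it Relative adjoint transcendental classes and Albanese map of compact K\"ahler manifolds with nef Ricci curvature.} Adv. Stud. Pure Math. {\bf 74} (2017), 335--356.

\bibitem[Sch12]{Sch12} G.~Schumacher: {\it Positivity of relative canonical bundles and applications.} Invent. Math. {\bf 190} (2012), 1--56.

\bibitem[Tsu88]{Ts88} H.~Tsuji: {\it Existence and degeneration of K\"ahler-Einstein metrics on minimal algebraic varieties of general type.} Math. Ann. {\bf 281} (1988), 123--133.

\bibitem[Ver87]{Ver87} A.~Verjovsky: {\it A uniformization theorem for holomorphic foliations.} Contemp. Math. {\bf 58}, Part III (1987), 233--253.

\bibitem[Wa12]{Wa12} Y.~Wang: {\it On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations.} Math. Res. Lett. {\bf 19} (2012), 939--946.

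\bibitem[Yau78]{Yau78} S.-T.~Yau: {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I.} Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\end{thebibliography}

\end{document}
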